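\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Hess}{\operatorname{Hess}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}
\begin{center}
{\Large\bf Global regularity for quasilinear Schr\"odinger equations and capillary fluids on the circle and on the line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
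\end{center}
\vskip0.4cm
\noindent{\bf Abstract.} {\small We consider one-dimensional quasilinear Schr\"odinger equations whose Hamiltonian is quadratic in the derivative, and show that smooth solutions of any size persist as long as their values stay in a compact set. This gives global solutions for all smooth data for the superfluid film equation and the relativistic laser equation. For the Euler-Korteweg system with arbitrary capillarity, it shows that a singularity requires vacuum or infinite density.}

\section{Introduction, main results and notations}
\subsection{Introduction}
Let $\M$ be the circle $\T=\R/2\pi\Z$ or the line $\R$. We study the global existence of smooth solutions to
$$
\left\{\begin{array}{l}
u_t=a(u)\,J\,\nabla_xu_x+Z(u),\quad (t,x)\in\R\times\M,\\
u(0,x)=u_0(x).
\end{array}\right.\leqno{\mbox{(QS)}}
$$
Here $u$ takes values in an oriented Riemannian surface $(\Sigma,g)$ without boundary, $\nabla$ is the Levi-Civita connection, $J$ is the rotation by $\pi/2$, $a>0$ is a smooth function and $Z$ is a smooth vector field. The equation is quasilinear unless $a$ is constant.

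Every Hamiltonian equation for a complex-valued function of the form
\begin{equation}\label{ham}
iu_t=\frac{\delta H}{\delta u},\qquad H(u)=\int_\M\Bigl(\frac12\,\Gamma(u)u_x\cdot u_x+W(u)\Bigr)dx,
\end{equation}
with $\Gamma$ a positive definite real $2\times2$ matrix, is a case of (QS), with $a=\sqrt{\det\Gamma}$ (see the appendix). There are two classical examples. The first is
$$
iu_t+u_{xx}+\kappa\,h'(|u|^2)\,u\,\partial_x^2h(|u|^2)=F'(|u|^2)\,u ,\leqno{\mbox{(QNLS)}}
$$
which describes superfluid films when $h(s)=s$, and the relativistic self-channeling of a laser in a plasma when $h(s)=\sqrt{1+s}$ (cf. \cite{BHS}, \cite{CJS}). The second is the Euler-Korteweg system for a fluid with density $\rho$, velocity $v$ and capillarity $K(\rho)>0$,
$$
\left\{\begin{array}{l}
\rho_t+(\rho v)_x=0,\\
v_t+vv_x+(G'(\rho))_x=\bigl(K(\rho)\rho_{xx}+\frac12K'(\rho)\rho_x^2\bigr)_x .
\end{array}\right.\leqno{\mbox{(EK)}}
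$$

The local theory is well developed, on the line (\cite{Po}, \cite{LP}, \cite{KPV}, \cite{BDD}, \cite{MMT}) and on the circle (\cite{FI1}, \cite{BMM}). It requires more regularity than the energy controls. For this reason global existence has remained open even when the energy is coercive, and the stability theorems for solitary waves hold only during the lifespan of the solution (cf. \cite{CJS}).

The global results that we know of are of two kinds. The first concerns small data on Euclidean space. De Bouard, Hayashi and Saut \cite{BHS} treated the relativistic equation in dimensions two and three, and Audiard and Haspot \cite{AH} treated irrotational solutions of the Euler-Korteweg system in dimensions at least three. On the line, Ifrim and Tataru \cite{IT} obtained global solutions for small data without localization, for cubic defocusing equations with phase rotation symmetry. On the circle the small data theory gives long but finite lifespans (cf. \cite{FI2}).

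The second kind concerns equations that are in fact semilinear. This includes (EK) with $K=c/\rho$, which reduces to the nonlinear Schr\"odinger equation, and with $K=c/\rho^5$, which reduces to a Boussinesq equation \cite{BS}. It also includes Schr\"odinger maps, that is $a=1$ and $Z=0$, for which global regularity is due to Chang, Shatah and Uhlenbeck \cite{CSU}, Rodnianski, Rubinstein and Staffilani \cite{RRS}, and Wang and Zhou \cite{WZ}.

We prove global regularity for (QS) with no assumption of smallness, symmetry or sign. Our use of a gauge follows Molinet's work \cite{Mo} on the periodic Benjamin-Ono equation, where Tao's gauge transform \cite{Tao} is combined with space-time estimates.

\subsection{Notations}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\lesssim_MB$ if $C$ may also depend on $M$. The $L^p$ norm in space is $\|\cdot\|_p$. Fourier multipliers are denoted by $m(D)$, and sums over $R$ run over $1,2,4,\dots$

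The surface $\Sigma$ is isometrically embedded in some $\R^d$, and Sobolev norms of maps refer to this embedding. We write $\langle\cdot,\cdot\rangle$ for $g$. Tangent planes are regarded as complex lines, with $i$ acting as $J$.

For an integer $n\ge2$ or $n=\infty$, let $\mathcal X^n$ be the set of maps $u:\M\to\Sigma$ with relatively compact range and $u_x\in H^n$. An {\it $\mathcal X^n$-solution} on an interval $I$ is a classical solution such that, for every compact $I'\subset I$, the set $u(I'\times\M)$ is relatively compact and $u_x(t)$ is bounded in $H^n$ for $t\in I'$. If $n=\infty$, this means bounded in every $H^k$.

\subsection{Main results}
\begin{theorem}\label{main}
Let $\M=\T$ or $\R$, $2\le n\le\infty$ and $u_0\in\mathcal X^n$. Then {\rm(QS)} has a unique maximal $\mathcal X^n$-solution $u$, defined on an open interval $(T_-,T_+)$. If $T_+<\infty$, then $u([0,T_+)\times\M)$ is not relatively compact in $\Sigma$, and similarly for $T_-$. In particular, all solutions are global if $\Sigma$ is compact.

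Moreover, let $0<T<T_+$.
\begin{enumerate}
\item If $u$ takes values in the compact set $\K$ and $\|u_x\|_2\le M$ on $[0,T]$, then with $C=C(\K,M)$,
\begin{equation}\label{growth}
\|u_x(t)\|_{H^1}\le Ce^{Ct}\bigl(1+\|\partial_xu_0\|_{H^1}\bigr),\qquad 0\le t\le T .
\end{equation}
\item For each $M'$ there are $\delta,C>0$ with the following property. If $\tilde u_0\in\mathcal X^n$, $\|\partial_x\tilde u_0\|_{H^2}\le M'$ and $\|\tilde u_0-u_0\|_2\le\delta$, then $\tilde u$ exists on $[0,T]$ and $\|\tilde u(t)-u(t)\|_2\le C\|\tilde u_0-u_0\|_2$ there.
\end{enumerate}
\end{theorem}

In the two examples, the conservation laws control the range of the solution.

\begin{cor}\label{corS}
Let $\kappa\in\R$ and let $h,F$ be smooth real functions on $[0,\infty)$ with $F(0)=0$. Suppose that $\gamma(r)=1+2\kappa r^2h'(r^2)^2$ is positive, and put $\Theta(r)=\int_0^rs\sqrt{\gamma(s)}\,ds$. If
\begin{equation}\label{sub}
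\lim_{r\to\infty}\Theta(r)=\infty\quad\mbox{and}\quad\liminf_{r\to\infty}\frac{F(r^2)}{r^2\,\Theta(r)^2}\ge0,
\end{equation}
then for every integer $k\ge3$ and every $u_0\in H^k(\M)$, {\rm(QNLS)} has a unique global solution $u\in L^\infty_{loc}(\R;H^k(\M))$.
\end{cor}

\begin{cor}\label{corK}
Let $K>0$ and $G$ be smooth on $(0,\infty)$. Let $\rho_0>0$, with $\rho_0$ and $1/\rho_0$ bounded, and let $(\partial_x\rho_0,v_0)\in H^n(\M)$, $n\ge2$. Then {\rm(EK)} has a unique maximal solution in this class. If its existence time $T_+$ is finite, then $\rho+1/\rho$ is unbounded on $[0,T_+)\times\M$.

Suppose further that $G\ge0=G(\bar\rho)$, where $\bar\rho>0$ is the mean value of $\rho_0$ if $\M=\T$, and $\rho_0-\bar\rho\in L^2$ if $\M=\R$. Then the solution is global provided that
\begin{equation}\label{thr}
\int_\M\Bigl(\frac{\rho_0v_0^2+K(\rho_0)(\partial_x\rho_0)^2}2+G(\rho_0)\Bigr)dx<2\min\Bigl\{\int_0^{\bar\rho}\!\sqrt{2KG},\ \int_{\bar\rho}^\infty\!\sqrt{2KG}\Bigr\}.
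\end{equation}
\end{cor}

\begin{rem}{\rm
Corollary \ref{corS} applies to the relativistic equation, for which $\kappa=-2$, $h(s)=\sqrt{1+s}$, $F'(s)=(1+s)^{-1/2}-1$ and $\gamma(r)=(1+r^2)^{-1}$. For $h(s)=s$ and $\kappa>0$ it applies to every $F\ge0$ and to the focusing cubic and quintic nonlinearities. In that case (\ref{sub}) amounts to $p<7$ for a focusing power $|u|^{p-1}u$, while blow-up occurs on the line for $p>7$ (cf. \cite{CJS}).}
\end{rem}

\begin{rem}{\rm
Adding an affine function to $G$ does not change (EK). Hence the condition $G\ge0=G(\bar\rho)$ can be arranged whenever the pressure is increasing, that is $G''>0$, and the right side of (\ref{thr}) is then positive. It is infinite if in addition $K=\rho^{-k}$ with $2\le k\le3$. In general vacuum can form. For $K=1/(4\rho)$ and $G=0$, the function $\Psi=1-e^{-it/2}\cos x$ gives a smooth solution $\rho=|\Psi|^2$, $v=\Im(\Psi_x/\Psi)$ on $0<t<2\pi$, whose density vanishes at a point at $t=2\pi$.}
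\end{rem}

\begin{rem}{\rm
Theorem \ref{main} concerns regular solutions. We do not claim well-posedness in the energy space.}
\end{rem}

Two features of \cite{Mo} have counterparts in the proof. The first is the gauge transform, that is, multiplication by the exponential of $i$ times a primitive of the unknown. We flatten the principal part, as in \cite{LP} and \cite{BDD}, and apply such a gauge to $u_x$. All the quadratic terms then cancel. The derivative of the resulting $H^1$ energy is quartic to leading order, and the one quartic term that we could not estimate, $|w|^2|w_y|^2$, is absent from it.

The second feature is that Bourgain regularity with a loss of derivatives, read directly from the equation, can be enough. In \cite{Mo} the solution has modulation regularity one at the price of one space derivative. In the same way, we control the gauged unknown $w$ only through its mass and
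$$\|w\|_{H^1}+\|(\partial_t-i\partial_y^2)w\|_2 .$$
This norm tolerates bounded drifts and cutoffs in space, so the circle and the line can be treated together.

The quartic terms are estimated by bilinear virial identities of the type found in \cite{PV} and \cite{CGT}. The use of $\partial_y|w|^2\in L^2_{t,y}$ to close an energy estimate on the circle is due to Wang and Zhou \cite{WZ}, in the case $a=1$. When $a$ is not constant, resonant terms without phase invariance appear. We handle them by a division of symbols, in the spirit of Ifrim and Tataru \cite{IT}.

\medskip
{\it Plan of the paper.} Section 2 contains the estimates for the linear Schr\"odinger equation. Section 3 introduces the gauge and proves the main a priori bound. Local existence is shown in Section 4 and uniqueness in Section 5. The main results are proved in Section 6. The appendix treats a parabolic approximation and puts the two models in the form (QS).

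\section{Linear estimates}
In this section functions are defined on $[0,T]\times\R$ and are smooth in $t$ with values in the Schwartz class. No constant depends on $T$. We set
$$
L=\partial_t-i\partial_y^2,\qquad B_1(f,g)=(f\bar g)_y,\qquad B_2(f,g)=f_yg-fg_y .
$$
Note that $|B_k(f,g)|=|B_k(g,f)|$.

\begin{lem}\label{bil}
Let $A_1=\|f_y\|_2\|g\|_2+\|f\|_2\|g_y\|_2$ and $A_2=\|Lf\|_2\|g\|_2+\|f\|_2\|Lg\|_2$. Then for $k=1,2$,
$$
\int_0^T\|B_k(f,g)\|_2^2\,dt\lesssim\int_0^TA_1A_2\,dt+\sum_{t\in\{0,T\}}\|f\|_2\|g\|_2A_1 .
$$
\end{lem}
{\it Proof.} For $k=1$ put $U(t,y,z)=f(t,y+z)\bar g(t,y-z)$. Then $U_t=iU_{yz}+V$, and the norms of $U$, $\nabla U$ and $V$ in $L^2(\R^2)$ are bounded by constant multiples of $\|f\|_2\|g\|_2$, $A_1$ and $A_2$ respectively. We have
$$
\frac d{dt}\Im\iint_{z>0}\bar UU_y=2\Im\iint_{z>0}\bar U_tU_y=\int|U_y(t,y,0)|^2dy+2\Im\iint_{z>0}\bar VU_y ,
$$
and $U_y(t,y,0)=B_1(f,g)$. It remains to integrate in time.

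For $k=2$ put $U=f(y+z)g(y-z)-f(y-z)g(y+z)$. Then $U_t=\frac i2(U_{yy}+U_{zz})+V$ with the same bounds. Since $U$ vanishes on $z=0$,
$$
\frac d{dt}\Im\iint_{z>0}\bar UU_z=2\Im\iint_{z>0}\bar U_tU_z=\frac12\int|U_z(t,y,0)|^2dy+2\Im\iint_{z>0}\bar VU_z ,
$$
and $U_z(t,y,0)=2B_2(f,g)$. \fin

We shall apply this to a function $w$ satisfying, for a constant $M$ and a function $N$,
\begin{equation}\label{hw}
\|w(t)\|_2\le M,\qquad\|w(t)\|_{H^1}+\|Lw(t)\|_2\le N(t).
\end{equation}
All the bounds will be in terms of
\begin{equation}\label{defB}
\B=\int_0^TN(t)^2dt+\sum_{t\in\{0,T\}}\|w(t)\|_2\,N(t).
\end{equation}

\begin{lem}\label{lin}
Assume {\rm(\ref{hw})}. Then
\begin{equation}\label{L8}
\int_0^T\|w\|_8^8\,dt\lesssim_M\B .
\end{equation}
If $m,\tilde m\in C_0^\infty(-\pi,\pi)$ satisfy $|m(\xi)|\le|\xi|$ and $|\tilde m|\le1$, then for $k=1,2$, uniformly in $m$ and $\tilde m$,
\begin{equation}\label{sq}
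\sum_R\int_0^T\bigl\|B_k\bigl(m(D/R)w,\tilde m(D/R)w\bigr)\bigr\|_2^2\,dt\lesssim_M\B .
\end{equation}
\end{lem}
{\it Proof.} Apply the Gagliardo-Nirenberg inequality $\|f\|_4^4\lesssim\|f\|_1^2\|f_y\|_2^2$ to $f=|w|^2$. This gives $\|w\|_8^8\lesssim M^4\|B_1(w,w)\|_2^2$, and (\ref{L8}) follows from Lemma \ref{bil}.

For (\ref{sq}) let $f_R=m(D/R)w$. The corresponding quantities in Lemma \ref{bil} satisfy
$$
A_{1,R}+A_{2,R}\lesssim M\bigl(\|\partial_yf_R\|_2+\|Lf_R\|_2\bigr)+N\|f_R\|_2 .
$$
Since $\sum_R|m(\xi/R)|^2\lesssim1$, Plancherel's theorem gives, at each time,
$$
\sum_R\|f_R\|_2^2\lesssim\|w\|_2^2,\qquad\sum_R(A_{1,R}+A_{2,R})^2\lesssim M^2N^2 .
$$
We conclude by the Cauchy-Schwarz inequality in $R$. \fin

For $\xi\in\R^4$ put $S=\xi_1+\xi_2+\xi_3-\xi_4$, and define
$$
\Op_m(f_1,\dots,f_4)(y)=\frac1{(2\pi)^4}\int_{\R^4}e^{iyS}m(\xi)\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)\overline{\hat f_4(\xi_4)}\,d\xi .
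$$
We write $\Op_m[w]$ when all four arguments equal $w$. We say that $m$ is a symbol of order $s$ if $|\partial^\nu m(\xi)|\lesssim_\nu(1+|\xi|)^{s-|\nu|}$ for all $\nu$. The Coifman-Meyer theorem (\cite{CM}, \cite{GT}) states that, for $m$ of order $0$,
\begin{equation}\label{CM}
\|\Op_m(f_1,\dots,f_4)\|_p\lesssim\prod_{l=1}^4\|f_l\|_{p_l},\qquad1<p_l<\infty,\quad\frac1p=\sum_l\frac1{p_l}\le1 .
\end{equation}

\section{Gauge transform and nonlinear estimates}
In Sections 3 to 5 we assume that $\Sigma$ is compact. Constants may depend on $(\Sigma,g,a,Z)$.

\subsection{Gauge transform}
On $\Sigma$ we define a function, a one-form and a connection on $T\Sigma$ by
$$
\sigma=\tfrac14\log a,\qquad\theta(\cdot)=d\sigma(J\,\cdot),\qquad\D=\nabla-i\theta .
$$
The connection $\D$ preserves $g$ and commutes with $J$. Let $u$ be an $\mathcal X^\infty$-solution, and pull these objects back by $u$. We set
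$$
Y=e^{2\sigma}\partial_x,\quad\alpha=d\sigma(Yu),\quad\beta=\theta(Yu),\quad X=\partial_t+2\beta Y,\quad d\mu=e^{-2\sigma}dx .
$$
The new unknown and its derivatives are
$$
\phi=e^\sigma u_x,\qquad\phi_n=\D_Y^n\phi .
$$
Thus $Yu=e^\sigma\phi$, and $\alpha,\beta$ are real linear forms in $\phi$. The component of $\phi$ in a $\D_Y$-parallel frame is its component in a $\nabla_Y$-parallel frame multiplied by $\exp(-i\int^x\beta\,d\mu)$. This factor is the analogue of the gauge of \cite{Tao} and \cite{Mo}.

\begin{lem}\label{gauge}
We have
\begin{equation}\label{eqphi}
\D_X\phi=i\D_Y^2\phi-\bigl(\tfrac12P+iQ\bigr)\phi+\nabla_\phi Z,
\end{equation}
where
\begin{align}
P&=2\Hess\sigma(Yu,JYu)+4\alpha\beta-2\,d\sigma(Z),\label{defP}\\
Q&=\Hess\sigma(Yu,Yu)+3\alpha^2+\beta^2+\theta(Z).\label{defQ}
\end{align}
Moreover,
\begin{equation}\label{XY}
[X,Y]=-PY,\qquad\frac d{dt}\int f\,d\mu=\int(Xf+Pf)\,d\mu,
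\end{equation}
and there is a smooth function $k$ on $\Sigma$ such that
\begin{equation}\label{comm}
\D_X\D_Y=\D_Y\D_X-P\D_Y+i\Omega,
\end{equation}
\begin{equation}\label{Om}
\Omega=k(u)\bigl(Y|\phi|^2-2\alpha|\phi|^2+2e^{-\sigma}\langle Z,J\phi\rangle\bigr).
\end{equation}
\end{lem}
{\it Proof.} Differentiating (QS) gives $\nabla_tu_x=i\nabla_x(a\nabla_xu_x)+\nabla_{u_x}Z$. Since $Y\sigma=\alpha$,
$$
e^\sigma\nabla_x(a\nabla_xu_x)=(\nabla_Y+\alpha)(\nabla_Y-\alpha)\phi=(\nabla_Y^2-Y\alpha-\alpha^2)\phi .
$$
Substituting $\nabla_Y=\D_Y+i\beta$ and $\nabla_t=\D_t+i\theta(u_t)$, we obtain (\ref{eqphi}) with
\begin{equation}\label{PQ}
P=2(Y\beta-\sigma_t),\qquad Q=\theta(u_t)+Y\alpha+\alpha^2+\beta^2 .
\end{equation}
Now (QS) can be written as
\begin{equation}\label{ut}
u_t=J(\nabla_YYu-2\alpha Yu)+Z .
\end{equation}
Therefore
\begin{align*}
\sigma_t&=\theta(\nabla_YYu)-2\alpha\beta+d\sigma(Z),&Y\beta&=\theta(\nabla_YYu)+\Hess\sigma(Yu,JYu),\\
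\theta(u_t)&=-d\sigma(\nabla_YYu)+2\alpha^2+\theta(Z),&Y\alpha&=d\sigma(\nabla_YYu)+\Hess\sigma(Yu,Yu).
\end{align*}
The second derivatives of $u$ cancel in (\ref{PQ}), which proves (\ref{defP}) and (\ref{defQ}).

The identities (\ref{XY}) follow from (\ref{PQ}), since $[\partial_t,Y]=2\sigma_tY$ and $\int Yf\,d\mu=0$. Finally, the curvature of $\D$ is an imaginary two-form on $\Sigma$, so it can be written as $2ike^{-2\sigma}\langle\cdot,J\,\cdot\rangle$. This gives (\ref{comm}) with $\Omega=2ke^{-2\sigma}\langle Xu,JYu\rangle$. Formula (\ref{Om}) follows from (\ref{ut}) and $|Yu|^2=e^{2\sigma}|\phi|^2$. \fin

We introduce the energies
$$
E_n=\int_\M|\phi_n|^2d\mu,\qquad\E_n=E_0+\dots+E_n .
$$
Note that $E_0=\|u_x\|_2^2$ and $\|\phi\|_\infty^2\lesssim\E_1$. The vector $\phi_n$ equals $e^{(2n+1)\sigma}\partial_x^{n+1}u$ plus a polynomial in lower derivatives of $u$, with coefficients smooth in $u$ and no constant term. Hence, for $n\ge1$, each of $\E_n$ and $\|u_x\|_{H^n}$ is bounded in terms of the other. For $n=1$ the polynomial is $O(|u_x|^2)$, so
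\begin{equation}\label{equiv}
\E_1\lesssim_M\|u_x\|_{H^1}^2\lesssim_M\E_1\qquad\mbox{if }\|u_x\|_2\le M .
\end{equation}
The rest of this section proves the main estimate of the paper.

\begin{pro}\label{key}
Let $u$ be an $\mathcal X^\infty$-solution on $[0,T]$ with $\|u_x(t)\|_2\le M$. There is $C=C(M)$, independent of $T$, such that
$$
1+\E_1(t)\le Ce^{Ct}\bigl(1+\E_1(0)\bigr),\qquad0\le t\le T .
$$
\end{pro}

\subsection{Proof of Proposition \ref{key}}
We begin with the three quartic terms that will occur. Double integrals are taken over $[0,T]\times\R$.

\begin{lem}\label{quart}
Let $w,c$ be smooth and compactly supported in $[0,T]\times\R$. Assume {\rm(\ref{hw})} and
\begin{equation}\label{hc}
\|c(t)\|_\infty\le M,\qquad\|c_t(t)\|_2+\|c_{yy}(t)\|_2\le M+N(t).
\end{equation}
Then
\begin{equation}\label{q1}
\Bigl|\iint c\,w^2|w_y|^2\Bigr|+\Bigl|\iint c\,|w|^2w_y^2\Bigr|\lesssim_M\B,
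\end{equation}
\begin{equation}\label{q2}
\Bigl|\iint c\,(|w|^2)_y\Im(\bar ww_y)\Bigr|\lesssim_M\B+\iint|c_y|\,|w|^3|w_y| .
\end{equation}
\end{lem}
{\it Proof.} The inequality $\|w\|_\infty^2\lesssim\|w\|_2N$ gives
$$
\|w\|_4^4\lesssim_M\|w\|_2N\le N^2,\qquad\|w\|_6^3\lesssim_MN,\qquad\|w\|_8^4\lesssim_MN^2 .
$$
Together with (\ref{L8}), this yields
\begin{equation}\label{err}
\sum_{t\in\{0,T\}}\|w\|_4^4+\int_0^T\Bigl(\|w\|_4^4+\|Lw\|_2\|w\|_6^3+(M+N)\|w\|_8^4\Bigr)dt\lesssim_M\B .
\end{equation}

Put $j=\Im(\bar ww_y)$. Since $\partial_t|w|^2=-2j_y+2\Re(\bar wLw)$,
$$
\iint c\,(|w|^2)_yj=\frac14\Bigl[\int c|w|^4\Bigr]_0^T-\iint\Bigl(\frac14c_t|w|^4+c|w|^2\Re(\bar wLw)+c_y|w|^2j\Bigr).
$$
So (\ref{q2}) follows from (\ref{err}).

The integrals in (\ref{q1}) are $\iint c\,\Op_p[w]$ with $p=\xi_3\xi_4$ and $p=-\xi_1\xi_2$. Let
$$
\Phi=\xi_1^2+\xi_2^2+\xi_3^2-\xi_4^2,\quad\Lambda_1=(\xi_1-\xi_4)(\xi_2-\xi_3),\quad\Lambda_2=(\xi_2-\xi_4)(\xi_1-\xi_3).
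$$
The only common zero of $S,\Phi,\Lambda_1,\Lambda_2$ is the origin. Indeed, if $\Lambda_1=\Lambda_2=0$, then three of the four frequencies are equal. If also $S=0$, then up to a permutation of the first three entries, $\xi=(s,s,s,3s)$ or $\xi=(s,s,-s,s)$. In these cases $\Phi=-6s^2$ and $\Phi=2s^2$ respectively. By homogeneity,
$$
\Delta:=1+S^4+\Phi^2+\Lambda_1^2+\Lambda_2^2\gtrsim1+|\xi|^4 .
$$
Hence $r=p/\Delta$ is a symbol of order $-2$, and
\begin{equation}\label{div}
p=r+S^2(S^2r)+\Phi(\Phi r)+\Lambda_1^2r+\Lambda_2^2r .
\end{equation}
The symbols $r$, $S^2r$ and $\Phi r$ are of order $0$. We treat the terms of (\ref{div}) in turn.

$\bullet$ {\it The first two terms.} We have $\Op_{S^2m}[w]=-\partial_y^2\Op_m[w]$. By (\ref{CM}), these terms contribute at most a constant times $\int_0^T(M\|w\|_4^4+\|c_{yy}\|_2\|w\|_8^4)\,dt$, which is controlled by (\ref{err}).

$\bullet$ {\it The third term.} Let $m=\Phi r$. Then $\partial_t\Op_m[w]+i\Op_{\Phi m}[w]$ is the sum of the four terms obtained from $\Op_m[w]$ by replacing one argument with $Lw$. We integrate by parts in time and use (\ref{CM}) to get
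$$
\Bigl|\iint c\,\Op_{\Phi m}[w]\Bigr|\lesssim_M\sum_{t\in\{0,T\}}\|w\|_4^4+\int_0^T\bigl(\|c_t\|_2\|w\|_8^4+\|Lw\|_2\|w\|_6^3\bigr)dt .
$$
This is again controlled by (\ref{err}).

$\bullet$ {\it The last two terms.} They are treated in the same way, with $\xi_1$ and $\xi_2$ exchanged, so we consider $\Lambda_1^2r$. Take a smooth dyadic decomposition $r=\sum_Rr_R$ such that the functions $R^2r_R(R\,\cdot)$ are supported in $[-2,2]^4$ and bounded in every $C^k$. Let $\zeta\in C_0^\infty(-\pi,\pi)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $[-2,2]$. Expanding in Fourier series,
$$
r_R(\xi)=R^{-2}\sum_{\nu\in\Z^4}\gamma_{R,\nu}\prod_{l=1}^4\zeta(\xi_l/R)e^{i\nu_l\xi_l/R},\qquad\sum_\nu\sup_R|\gamma_{R,\nu}|<\infty .
$$
Now write
$$
R^{-2}\Lambda_1^2=\Lambda_1\Bigl(\frac{\xi_1}R-\frac{\xi_4}R\Bigr)\Bigl(\frac{\xi_2}R-\frac{\xi_3}R\Bigr)
$$
and expand the last two factors. For fixed $\nu$ we obtain four symbols of the form $\pm\gamma_{R,\nu}\Lambda_1\prod_lm_l(\xi_l/R)$, with $m_l$ independent of $R$. In each of the pairs $(m_1,m_4)$ and $(m_2,m_3)$, one function is bounded by $|\xi|$ and the other by $1$. The symbol $\Lambda_1\prod_lm_l(\xi_l/R)$ corresponds to the product
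$$
-B_1\bigl(m_1(D/R)w,\overline{m_4}(D/R)w\bigr)\,B_2\bigl(m_2(D/R)w,m_3(D/R)w\bigr).
$$
We bound $|c|$ by $M$, apply the Cauchy-Schwarz inequality in $(t,y,R)$ and use (\ref{sq}) twice. The result is $\lesssim_M\B\sup_R|\gamma_{R,\nu}|$, which we sum over $\nu$. \fin

We return to the solution $u$. Until the end of the section, constants may depend on $M$.

\subsubsection{The energy identity}
By (\ref{eqphi}) and (\ref{comm}),
$$
\D_X\phi_1=i\D_Y^2\phi_1-\bigl(\tfrac32P+iQ\bigr)\phi_1-\bigl(\tfrac12YP+iYQ-i\Omega\bigr)\phi+\D_Y(\nabla_\phi Z).
$$
Since $\int\langle i\D_Y^2\phi_1,\phi_1\rangle d\mu=0$, (\ref{XY}) gives $E_1'=\int\mathcal I\,d\mu$, where
\begin{equation}\label{I}
\mathcal I=-2P|\phi_1|^2-\tfrac12(YP)\,Y|\phi|^2+2(\Omega-YQ)\langle i\phi,\phi_1\rangle+2\langle\D_Y(\nabla_\phi Z),\phi_1\rangle .
\end{equation}
We shall treat as errors all terms bounded by
$$
\mathcal R=|\phi|^2+|\phi_1|^2+|\phi|^8 .
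$$
These include $|\phi|^m|\phi_1|$ for $1\le m\le4$.

Choose a real $\chi\in C_0^\infty(-\pi,\pi)$ with $\sum_{l\in\Z}\chi(x-\pi l)^4=1$, and $\tilde\chi\in C_0^\infty(-\pi,\pi)$ equal to $1$ near the support of $\chi$. Let $\chi_l,\tilde\chi_l$ be their translates by $x_l=\pi l$, and let $I_l=[x_l-\pi,x_l+\pi]$. On the line, $l$ runs over $\Z$. On the circle we lift $u$ to $\R$ and let $l$ run over $\{0,1\}$. In both cases
\begin{equation}\label{loc}
E_1(T)-E_1(0)=\sum_l\int_0^T\!\!\int_{I_l}\chi_l^4\,\mathcal I\,d\mu\,dt .
\end{equation}
Put $N_l^2=\int_{I_l}(|\phi|^2+|\phi_1|^2)d\mu$. Then
\begin{equation}\label{Nl}
\sum_lN_l^2\lesssim\E_1,\qquad\|\phi\|_{L^\infty(I_l)}^2\lesssim\|\phi\|_{L^2(I_l)}N_l\lesssim N_l .
\end{equation}

\subsubsection{Local coordinates and frames}
Fix $l$. The estimates below hold on $I_l$, uniformly in $l$. Define
$$
y(t,x)=\int_{x_l}^xe^{-2\sigma}dx'-2\int_0^t\beta(t',x_l)\,dt' .
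$$
In the coordinates $(t,y)$ we have $Y=\partial_y$, $d\mu=dy$ and $X=\partial_t+b\,\partial_y$, where $b=Xy$. The function $b$ vanishes at $x=x_l$, and $Yb=P$ by (\ref{XY}). Since $|P|\lesssim1+|\phi|^2$,
\begin{equation}\label{b}
|b|\lesssim1 .
\end{equation}
Let $\mathbf e$ be a unit vector field along $u$ with $\D_t\mathbf e=0$ on $x=x_l$ and $\D_Y\mathbf e=0$ everywhere. Then $\D_X\mathbf e=iA\mathbf e$, where $A$ is real and vanishes at $x=x_l$. Applying (\ref{comm}) to $\mathbf e$ gives
$$
YA=-\Omega=-Y(k|\phi|^2)+O(|\phi|+|\phi|^3).
$$
Hence, by (\ref{Nl}),
\begin{equation}\label{A}
|A|\lesssim1+\|\phi\|_{L^\infty(I_l)}^2\lesssim1+N_l .
\end{equation}

Write $\phi=\psi\mathbf e$, so that $\phi_1=\psi_y\mathbf e$, and set $w_l=\chi_l\psi$. We regard $w_l$ as a compactly supported function of $(t,y)$. Equation (\ref{eqphi}) becomes
$$
L\psi=-b\psi_y-iA\psi+O(|\psi|+|\psi|^3).
$$
Also $|Y\chi_l|\lesssim1$ and $|X\chi_l|+|Y^2\chi_l|\lesssim1+|\psi|$, and the same holds for $\tilde\chi_l$. Therefore
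$$
|Lw_l|\lesssim|\psi_y|+(1+|A|+|\psi|^2)|\psi| .
$$
By (\ref{Nl}) and (\ref{A}), and since $\|\phi\|_{L^2(I_l)}\lesssim\min(1,N_l)$, we get
\begin{equation}\label{wl}
\|w_l\|_2\lesssim\|\phi\|_{L^2(I_l)}\lesssim1,\qquad\|w_l\|_{H^1}+\|Lw_l\|_2\lesssim N_l .
\end{equation}

By a {\it coefficient} we mean a function $c=\mathcal T(u)(\mathbf e,\mathbf e)$, where $\mathcal T$ is a fixed smooth complex-valued two-tensor on $\Sigma$. This includes all smooth functions of $u$. We have $\D_Y\mathbf e=0$, $|\D_X\mathbf e|=|A|$, and $|Xu|\lesssim1+|\psi|^2+|\psi_y|$ by (\ref{ut}). So a coefficient satisfies
$$
|c|\lesssim1,\qquad|c_y|\lesssim|\psi|,\qquad|c_{yy}|+|Xc|\lesssim1+|\psi|^2+|\psi_y|+|A| .
$$
By (\ref{Nl}), (\ref{b}) and (\ref{A}), the function $\tilde c=\tilde\chi_lc$ then satisfies, in the coordinates $(t,y)$,
\begin{equation}\label{cl}
\|\tilde c\|_\infty\lesssim1,\qquad\|\tilde c_t\|_2+\|\tilde c_{yy}\|_2\lesssim1+N_l .
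\end{equation}

\subsubsection{End of the proof}
The part of $P$ that is quadratic in $\phi$ changes sign when $\phi$ is replaced with $J\phi$. This is seen from (\ref{defP}), since the Hessian is symmetric and $(\alpha,\beta)$ becomes $(\beta,-\alpha)$. Consequently $P$ contains no multiple of $|\psi|^2$, and
$$
P=\Re(p\psi^2)-2\,d\sigma(Z),\qquad Q=\Re(q\psi^2)+q_0|\psi|^2+\theta(Z),
$$
where $p,q,q_0$ are coefficients and $q_0$ is real. Up to terms that are $O(|\psi|+|\psi|^3)$, we have
$$
YP=2\Re(p\psi\psi_y),\qquad YQ=2\Re(q\psi\psi_y)+q_0(|\psi|^2)_y,\qquad\Omega=k(|\psi|^2)_y .
$$
Since $\langle i\phi,\phi_1\rangle=\Im(\bar\psi\psi_y)$, formula (\ref{I}) becomes
$$
\mathcal I=\Re\bigl(c_1\psi^2|\psi_y|^2+c_2|\psi|^2\psi_y^2\bigr)+c_3(|\psi|^2)_y\Im(\bar\psi\psi_y)+O(\mathcal R),
$$
with the coefficients $c_1=-3p-2iq$, $c_2=-p+2iq$ and $c_3=2(k-q_0)$.

Moving $\chi_l$ through the derivatives costs $O(|\psi|^4+|\psi|^3|\psi_y|)=O(\mathcal R)$. Thus $\chi_l^4\mathcal I$ is given by the same formula, with $w_l$ in place of $\psi$ and $\tilde c_j$ in place of $c_j$. By (\ref{wl}) and (\ref{cl}), Lemma \ref{quart} applies with $N$ a constant multiple of $N_l$. Let $\B_l$ be the corresponding quantity (\ref{defB}). The last integrand in (\ref{q2}) is $O(\mathcal R)$, because $|\partial_y\tilde c_3|\lesssim|\psi|$ on the support of $w_l$. Hence (\ref{loc}) gives
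$$
|E_1(T)-E_1(0)|\lesssim\sum_l\B_l+\int_0^T\!\!\int_\M\mathcal R\,d\mu\,dt .
$$
At each point, one of the translates of $\chi^4$ is at least $1/2$. So (\ref{L8}) yields
$$
\int_0^T\!\!\int_\M|\phi|^8d\mu\,dt\lesssim\sum_l\int_0^T\|w_l\|_8^8\,dt\lesssim\sum_l\B_l .
$$
Finally, by (\ref{Nl}), (\ref{wl}) and the Cauchy-Schwarz inequality in $l$,
$$
\sum_l\B_l\lesssim\int_0^T\E_1\,dt+\E_1(0)^{1/2}+\E_1(T)^{1/2}.
$$
We recall that $E_0\le M^2$, and absorb $\E_1(T)^{1/2}$ by Young's inequality. This gives
$$
1+\E_1(T)\lesssim1+\E_1(0)+\int_0^T\E_1\,dt .
$$
The same bound holds with any $t\le T$ in place of $T$, and Gronwall's lemma proves Proposition \ref{key}. \fin

\section{Local existence}
\subsection{Uniform estimate}
For $0\le\varepsilon\le1$ consider
\begin{equation}\label{eps}
u_t=a(u)(\varepsilon+J)\nabla_xu_x+Z(u)
\end{equation}
on the line or on a circle $\R/2\pi\lambda\Z$ with $\lambda\ge1$.

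\begin{lem}\label{tame}
Every $\mathcal X^\infty$-solution of {\rm(\ref{eps})} satisfies
\begin{equation}\label{En}
\frac d{dt}\E_n\le C_n(1+\|\phi\|_\infty)^{C_n}\E_n,\qquad n\ge1,
\end{equation}
with $C_n$ independent of $\varepsilon$ and $\lambda$.
\end{lem}
{\it Proof.} Let $\mathcal O_n$ denote any finite sum of terms $\mathcal T(u)(\phi_{n_1},\dots,\phi_{n_r})$, where $\mathcal T$ is a smooth tensor, $r\ge1$ and $n_1+\dots+n_r\le n$. Then $\D_Y\mathcal O_n=\mathcal O_{n+1}$. We apply the Gagliardo-Nirenberg inequalities to the component of $\phi$ in a $\D_Y$-parallel frame, in the variable $y$, on the line or on one period. They give
\begin{equation}\label{moser}
\|\mathcal O_n\|_2\le C(1+\|\phi\|_\infty)^C\E_n^{1/2},
\end{equation}
uniformly in $\lambda\ge1$.

The proof of Lemma \ref{gauge} remains valid when $Z$ is any vector field along $u$, if $\nabla_\phi Z$ is read as $e^{-\sigma}\nabla_YZ$. For (\ref{eps}) we have to add to $Z$ the field
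$$
\varepsilon a\nabla_xu_x=\varepsilon e^\sigma\bigl(\phi_1+(i\beta-\alpha)\phi\bigr).
$$
This adds $\varepsilon\mathcal O_1$ to each of $P,Q,\Omega$, and it adds $\varepsilon\phi_2+\varepsilon\mathcal O_1$ to the right side of (\ref{eqphi}). By (\ref{comm}) and induction,
$$
\D_X\phi_m=(i+\varepsilon)\D_Y^2\phi_m+\mathcal O_m+\varepsilon\mathcal O_{m+1}.
$$
Therefore, by (\ref{XY}),
$$
E_m'=-2\varepsilon E_{m+1}+\int\langle\mathcal O_m+\varepsilon\mathcal O_{m+1},\phi_m\rangle\,d\mu .
$$
We sum over $m\le n$ and use (\ref{moser}). The contribution of $\varepsilon E_{n+1}^{1/2}$ is absorbed by $-2\varepsilon E_{n+1}$, and (\ref{En}) follows. \fin

\subsection{Construction of a solution}
Let $u_0\in\mathcal X^\infty$. On a circle and for $\varepsilon>0$, equation (\ref{eps}) has a smooth solution, which continues as long as its Sobolev norms stay bounded (see the appendix). Since $\|\phi\|_\infty^2\lesssim\E_1$, the case $n=1$ of (\ref{En}) bounds $\E_1$ on an interval $[0,T_0]$ that depends only on a bound for $\E_1(0)$. Then (\ref{En}) bounds every $\E_n$ on $[0,T_0]$, uniformly in $\varepsilon$ and $\lambda$. The equation bounds the time derivatives. For $\M=\T$ we let $\varepsilon\to0$, and the Arzel\`a-Ascoli theorem gives an $\mathcal X^\infty$-solution of (QS) on $[0,T_0]$.

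For $\M=\R$, choose a smooth $2\pi$-periodic function $\eta$ with $\eta(x)=x$ on $[-1,1]$ and with two intervals of monotonicity per period. The maps $u_0(\lambda\eta(x/\lambda))$ have period $2\pi\lambda$ and equal $u_0$ on $[-\lambda,\lambda]$. For $m\ge1$, their $m$-th derivative is
$$
\eta'(x/\lambda)^m\,(\partial_x^mu_0)(\lambda\eta(x/\lambda))+O(1/\lambda).
$$
By a change of variables, this is bounded in $L^2$ over one period, uniformly in $\lambda$. We solve (\ref{eps}) with these data and $\varepsilon=1/\lambda$, and let $\lambda\to\infty$. A subsequence converges locally with all derivatives to an $\mathcal X^\infty$-solution of (QS) on $[0,T_0]$. Here $T_0$ depends only on a bound for $\|\partial_xu_0\|_{H^1}$.

\section{Uniqueness and regularity of the flow map}
\begin{lem}\label{uniq}
Let $u,\tilde u$ be $\mathcal X^2$-solutions on $[0,T]$ with $\|u_x\|_{H^2}+\|\tilde u_x\|_{H^2}\le M'$. There are $\delta,C>0$, depending only on $M'$ and $T$, such that $\|u(0)-\tilde u(0)\|_2\le\delta$ implies
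$$
\|u(t)-\tilde u(t)\|_2\le C\|u(0)-\tilde u(0)\|_2,\qquad0\le t\le T .
$$
\end{lem}
{\it Proof.} By the equation, $|\partial_t(u-\tilde u)|\lesssim|u-\tilde u|+|u_{xx}|+|\tilde u_{xx}|$. So $u-\tilde u$ is Lipschitz in time with values in $L^2$, also on the line.

For $p,p'\in\Sigma$ close to each other let $\Psi(p,p')=\exp_p^{-1}p'\in T_p\Sigma$. In normal coordinates centered at any point,
$$\Psi(p,p')=p'-p+O(|p|^3+|p'|^3).$$
Hence, on the diagonal of $\Sigma\times\Sigma$, we have $\nabla\Psi(\xi,\xi')=\xi'-\xi$ and $\nabla^2\Psi=0$.

As long as $u$ and $\tilde u$ are uniformly close, put $z=(u,\tilde u)$ and $V=\Psi(z)$. Then
$$
\nabla_tV-a(u)J\nabla_x^2V=\nabla\Psi(z_t)-a(u)J\bigl(\nabla\Psi(\nabla_xz_x)+\nabla^2\Psi(z_x,z_x)\bigr).
$$
After substituting (QS) for $z_t$, the right side is a smooth function of $(z,z_x,\nabla_xz_x)$ that vanishes whenever $z$ is on the diagonal. Since $z_x$ and $\nabla_xz_x$ are bounded, it is $O(|V|)$. We also have $\int\langle J\nabla_x^2V,V\rangle dx=0$, and $u_t$ is bounded. It follows that
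$$
\Bigl|\frac d{dt}\int\frac{|V|^2}{a(u)}\,dx\Bigr|\lesssim_{M'}\int|V|^2dx .
$$
As $|V|$ is comparable to $|u-\tilde u|$, Gronwall's lemma gives the estimate as long as the solutions remain uniformly close. Since $\|f\|_\infty^2\lesssim\|f\|_2\|f\|_{H^1}$, a continuity argument shows that they remain so on $[0,T]$ if $\delta$ is small. \fin

\section{Proof of Theorem \ref{main} and of its corollaries}
Reversing time amounts to reversing the orientation of $\Sigma$ and the sign of $Z$. We therefore consider only $t\ge0$.

\subsection{Proof of Theorem \ref{main}}
Suppose first that $\Sigma$ is compact and $u_0\in\mathcal X^\infty$. Sections 4 and 5 give a unique maximal solution. Since
$$
\frac d{dt}\|u_x\|_2^2=2\int\langle\nabla_{u_x}Z,u_x\rangle dx\lesssim\|u_x\|_2^2,
$$
the norm $\|u_x\|_2$ is bounded on bounded time intervals. By Proposition \ref{key} the same is true of $\E_1$, and then by (\ref{En}) of every $\E_n$. The local existence time depends only on $\|u_x\|_{H^1}$, so the solution is global. Moreover, $\sup_{[0,T]}\|u_x\|_{H^n}$ is bounded in terms of $T$ and $\|\partial_xu_0\|_{H^n}$. Estimate (\ref{growth}) follows from Proposition \ref{key} and (\ref{equiv}).

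If $u_0\in\mathcal X^n$ with $2\le n<\infty$, we mollify $u_0$ and project onto $\Sigma$. This gives $u_0^m\in\mathcal X^\infty$ with $u_0^m-u_0\to0$ in $H^{n+1}$. By the above bounds, Lemma \ref{uniq} and interpolation, $u^m-u^{m'}\to0$ in $C([0,T];H^s)$ for all $s<n+1$ and all $T$. Since $n+1>5/2$, the limit is a global $\mathcal X^n$-solution, and it satisfies (\ref{growth}). Uniqueness and assertion 2 follow from Lemma \ref{uniq}.

Now let $\Sigma$ be arbitrary. Any compact set $\K$ lies in the interior of a compact subsurface with smooth boundary. The double $\Sigma_\K$ of this subsurface is compact and oriented. By a partition of unity, it carries data $g,a,Z$ that agree with the given ones near $\K$. For maps with values in $\K$, the two equations and the two classes of solutions coincide. The $L^2$ distances defined by the two embeddings are comparable. So are the $H^1$ norms of $u_x$, with constants depending on $\|u_x\|_2$.

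Solutions have bounded $u_t$ on compact time intervals. Taking for $\K$ a neighborhood of the closure of the range of $u_0$, we thus get local existence. Uniqueness and assertion 1 follow from the compact case. So does assertion 2, since $\tilde u$ stays uniformly close to $u$ when $\delta$ is small.

Finally, suppose that $T_+<\infty$ and that $u([0,T_+)\times\M)$ has compact closure. Let $\K$ be a compact neighborhood of this closure. Then $u$ coincides with the global solution in $\Sigma_\K$, and the latter stays in $\K$ for some time after $T_+$. This contradicts maximality. \fin

\subsection{Proof of Corollary \ref{corS}}
By the appendix, (QNLS) is a case of (QS) on $\Sigma=\mathbb C$, with $g=\gamma(r)dr^2+r^2d\vartheta^2$ in polar coordinates. Apply Theorem \ref{main} with $n=k-1$. On compact subintervals of $[0,T_+)$ we have $|u_t|\lesssim|u|+|u_x|+|u_{xx}|$, so $u$ remains in $H^k$. The quantities
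$$
m=\int|u|^2dx,\qquad2H=\int\bigl(g(u_x,u_x)+F(|u|^2)\bigr)dx
$$
are conserved.

Let $r(t)=\|u(t)\|_\infty$ and $d(t)=\int g(u_x,u_x)dx$. We have $\inf_x|u|^2\le m/2\pi$ and $|\partial_x\Theta(|u|)|\le|u|\,g(u_x,u_x)^{1/2}$. Hence
$$
\Theta(r(t))\le C+(m\,d(t))^{1/2}.
$$
By (\ref{sub}), for each $\delta>0$ there is $C_\delta$ such that $-F(s^2)\le s^2(C_\delta+\delta\,\Theta(s)^2)$ for all $s\ge0$. Thus
$$
d(t)\le2H+m\bigl(C_\delta+\delta\,\Theta(r(t))^2\bigr).
$$
For $\delta$ small, these two inequalities bound $\Theta(r(t))$, and hence $r(t)$, on $[0,T_+)$. Therefore $T_+=\infty$. \fin

\subsection{Proof of Corollary \ref{corK}}
By the appendix, (EK) is equivalent to (QS) on a cylinder $(0,\infty)\times\R/\ell\Z$. A subset of this cylinder is relatively compact exactly when $\rho+1/\rho$ is bounded on it. So the first assertion follows from Theorem \ref{main}.

Under the further assumptions, the energy $H$ on the left of (\ref{thr}) is finite and conserved. On the circle, $\rho(t)$ takes the value $\bar\rho$, by conservation of mass. On the line, $\rho(t)-\bar\rho\in H^1$, since $\rho_t$ is locally bounded in $L^2$. In both cases, for every $x$,
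$$
H\ge\int_\M\sqrt{2K(\rho)G(\rho)}\,|\rho_x|\ge2\,\Bigl|\int_{\bar\rho}^{\rho(t,x)}\sqrt{2KG}\Bigr| .
$$
By (\ref{thr}), $\rho$ stays in a fixed compact subset of $(0,\infty)$, and the solution is global. \fin

\section{Appendix}
\subsection{The parabolic approximation}
We adapt the construction of Ding and Wang \cite{DW}. Let $\Sigma\subset\R^d$ be compact. Let $\Pi$ be the nearest point projection from a tubular neighborhood onto $\Sigma$, and let $\pi$ be the orthogonal projection onto the tangent plane. For $v$ with values in this neighborhood, consider on a circle the system
$$
v_t=\varepsilon a\bigl(v_{xx}-d^2\Pi(v)(v_x,v_x)\bigr)+aJ\pi v_{xx}+Z,\qquad v(0)=u_0,
$$
where $a,J,\pi,Z$ are evaluated at $\Pi(v)$. The symmetric part of the principal matrix is $\varepsilon a\,\mathrm{Id}$, so the system is strongly parabolic. It therefore has a local smooth solution, which continues as long as it stays in a compact part of the neighborhood and its Sobolev norms stay bounded (cf. \cite[Chapter 15]{Ta}).

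Let $\nu=v-\Pi(v)$. The range of $d\Pi(v)$ is tangent to $\Sigma$ at $\Pi(v)$. By the equation, the vector
$$
\nu_t-\varepsilon a\nu_{xx}=(\mathrm{Id}-d\Pi(v))(v_t-\varepsilon av_{xx})+\varepsilon a\,d^2\Pi(v)(v_x,v_x)
$$
is then also tangent there, and so it is orthogonal to $\nu$. Hence $\partial_t|\nu|^2\le\varepsilon a\,\partial_x^2|\nu|^2$, and $\nu=0$ by the maximum principle. Thus $v$ takes values in $\Sigma$ and solves (\ref{eps}).

\subsection{The models in geometric form}
In (\ref{ham}), $\delta H/\delta u$ is the gradient for the real Euclidean $L^2$ product. If $g$ is the metric with matrix $\Gamma$, then
$$\frac{\delta H}{\delta u}=-\Gamma(\nabla_xu_x-\grad W).$$
Regard $i$ as the Euclidean rotation by $\pi/2$. The matrix $i\Gamma$ is skew-adjoint for $g$, its square is $-\det\Gamma$, and $(\xi,i\Gamma\xi)$ is positively oriented for $\xi\ne0$. So $i\Gamma=\sqrt{\det\Gamma}\,J$, and (\ref{ham}) is (QS) with
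$$
a=\sqrt{\det\Gamma},\qquad Z=-aJ\grad W .
$$

Equation (QNLS) is (\ref{ham}) with
$$
H=\frac12\int\Bigl(|u_x|^2+\frac\kappa2\bigl(\partial_xh(|u|^2)\bigr)^2+F(|u|^2)\Bigr)dx .
$$
The corresponding metric is smooth on $\mathbb C$ and equals $\gamma(r)dr^2+r^2d\vartheta^2$.

For (EK), choose $\ell>0$, requiring $\int_\T v_0\in\ell\Z$ in the periodic case. Write $v=\vartheta_x$ with $\vartheta\in\R/\ell\Z$, and put
$$
u=\rho+i\vartheta,\qquad g=K(\rho)d\rho^2+\rho\,d\vartheta^2,\qquad W=G(\rho).
$$
Then (\ref{ham}) reads
$$
\rho_t=-(\rho\vartheta_x)_x,\qquad\vartheta_t=K(\rho)\rho_{xx}+\tfrac12K'(\rho)\rho_x^2-\tfrac12\vartheta_x^2-G'(\rho).
$$
Differentiating the second equation gives (EK). Conversely, given a solution of (EK), the second equation and $\vartheta_x=v$ are compatible and determine $\vartheta$ up to a constant. On the circle, $\vartheta$ is periodic modulo $\ell$ because $\int_\T v$ is conserved.

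\end{document}
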